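\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\newtheorem{remark}[subsection]{Remark}
\newtheorem{conjecture}[subsection]{Conjecture}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\sgrad}{\operatorname{sgrad}}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cP}{\mathcal P}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title{\Large\bf Exponential inviscid damping in symplectic fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The geodesic flow of a closed hyperbolic manifold is a steady solution of the Euler equation of symplectic fluids. We prove that it is nonlinearly asymptotically stable, with an exponential rate, under $C^k$-small vorticity perturbations supported in a shell away from the zero section. Every non-steady perturbed solution loses enstrophy in the limit, and its vorticity gradient grows exponentially. Steady flows with these properties exist on every closed symplectic four-manifold, for a suitable compatible metric, and on some closed manifolds of every higher even dimension.
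\end{abstract}

\bigskip

Ideal hydrodynamics is the geodesic flow of the $L^2$-metric on the group of volume-preserving diffeomorphisms \cite{Ar}. Arnold and Khesin \cite{AK} asked about the dynamics of the same flow on the group of symplectomorphisms. Ebin \cite{Eb} proved that its geodesics exist for all time. Khesin \cite{Kh} developed the Hamiltonian formalism and showed that in any dimension the motion is governed by a transported scalar, the symplectic vorticity, as it is for a 2D fluid. These results leave open what the solutions do as $t\to\infty$.

For a 2D fluid this is a central problem. According to conjectures of Yudovich and \v Sver\'ak, a generic solution has an unbounded vorticity gradient, and its vorticity orbit is not precompact in $L^2$; see \cite{DE,KMS}, and \cite{AS} for recent progress on the first statement. Relaxation of a whole neighborhood of a steady flow, known as inviscid damping, was proved by Bedrossian and Masmoudi \cite{BM} for the periodic Couette flow, and later for other shear flows and domains \cite{IJ,MZ,HIZ}. The theorem of \cite{BM} requires Gevrey smallness and gives algebraic decay. At lower regularity there are long-time instabilities \cite{DM}, and at low Sobolev regularity there are non-shear steady flows \cite{LZ}. (In an infinite channel vorticity can escape to infinity, and less regularity is needed \cite{GL}.)

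In this paper we determine the long-time behavior of all solutions near a class of steady symplectic flows in any dimension $2m\ge4$. The symplectic counterpart of the Couette flow is the geodesic flow on a cotangent bundle $T^*Q$. For hyperbolic $Q$ we prove, first, that perturbations which are small in a fixed $C^k$-norm relax to steady flows exponentially fast. Second, every non-steady solution in this neighborhood has a non-precompact orbit and an exponentially growing vorticity gradient. So the symplectic versions of both conjectures hold there. Third, we construct such steady flows on closed manifolds, including all closed symplectic four-manifolds. To our knowledge these are the first asymptotic stability results for symplectic fluids of dimension greater than two.

The closest earlier work is that of Chaubet, Han-Kwan and Rivi\`ere \cite{CHR}, to whom we owe the idea of drawing nonlinear damping from an Anosov geodesic flow. They prove exponential relaxation for Vlasov equations with a smooth interaction kernel, also for data supported away from the zero section. There the self-induced field decays together with its derivatives. In a fluid the velocity gradient has the size of the vorticity and does not decay, and even its boundedness has to be proved. We deal with this by a long-time version of Chemin's striated regularity \cite{Ch}. We combine it with the Reynolds--Orr energy identity and with the splitting of frequencies into cones used in hyperbolic dynamics \cite{BT,FS}.

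\section{Couette flows of symplectic fluids}

Let $(M^{2m},\omega)$ be a connected symplectic manifold with a compatible metric $g$. Integrals are taken with respect to $\mu=\omega^m/m!$, and $\sgrad\psi$ is defined by $i_{\sgrad\psi}\omega=-d\psi$. The Euler--Arnold equation on the group of Hamiltonian diffeomorphisms has the vorticity form \cite{Kh}
\begin{equation}\label{euler}
\partial_t\nu+L_u\nu=0,\qquad u=\sgrad\psi,\qquad \Delta\psi=\nu .
\end{equation}
For closed $M$ with $H^1(M,\R)=0$ this is also the equation on the group of all symplectomorphisms.

\subsection*{The geodesic flow as a steady fluid}

Let $Q^m$ be a closed Riemannian manifold, $N$ its unit cotangent bundle, and $X$ the generator of the geodesic flow $\Phi_\tau$ on $N$. Denote by $r$ the length of a covector, so that $T^*Q\setminus Q=\R_+\times N$. A covector $\xi$ on $\R_+\times N$ has components $\xi_r=\xi(\partial_r)$, $\xi_X=\xi(X)$, $\xi_H$ and $\xi_V$. The last two are its restrictions to the horizontal vectors of $N$ orthogonal to $X$ and to the vertical vectors. For a positive function $A(r)$ the formula
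\begin{equation}\label{metric}
|\xi|^2=A\,\xi_r^2+A^{-1}\xi_X^2+|\xi_H|^2+r^{-2}|\xi_V|^2
\end{equation}
defines a compatible metric $g_A$. For $A=1$ it is the Sasaki metric of $T^*Q$, and $\Delta(r^2/2)=m$. Thus {\it the geodesic flow is a steady symplectic flow of constant vorticity}. For $Q=S^1$ it is the classical Couette flow on the cylinder.

From now on $Q$ is connected, has curvature $-1$, and $m\ge2$. A {\it shell} is a set of the form $\{a\le r\le b\}$ with $0<a<b$. Fix a shell $W=\{a\le r\le b\}$ and a shell $W_0$ in its interior.

\begin{defn}
Let $M$ be either $T^*Q$ or a closed manifold containing a symplectic copy of a neighborhood of $\{r\le b\}\subset T^*Q$. A smooth function $\bar\psi$ on $M$ defines a {\rm Couette flow} if on $W$ one has $\bar\psi=r^2/2$ and $g=g_A$ with $0<A\le1$, while $\bar\nu=\Delta\bar\psi$ is locally constant outside $W_0$.
\end{defn}

For a function $\rho$ of zero mean supported in $W$, let $\Delta^{-1}\rho$ be the finite energy solution of the Poisson equation. It is defined by
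$$
\int(\nabla\Delta^{-1}\rho,\nabla h)=-\int\rho h\qquad\text{whenever }\nabla h\in L^2(M),
$$
and is normalized to have zero mean on $W$. In \eqref{euler} we take $\psi=\bar\psi+\Delta^{-1}(\nu-\bar\nu)$, which is automatic for closed $M$. If $\rho=\rho(r)$, then $\Delta^{-1}\rho$ is the function of $r$ given by
\begin{equation}\label{radial}
r^{m-1}A\,\partial_r\Delta^{-1}\rho=\int_a^r\rho(s)\,s^{m-1}ds,
\end{equation}
continued by constants on the two sides of $W$. Hence the vorticities $\bar\nu+\rho(r)$ are steady. We call them {\it shear flows}.

\subsection*{Asymptotic stability}

\begin{thm}\label{main}
Let $k=120m$. There are $\gamma,\eta>0$, depending only on $Q$, $W_0$ and $W$, with the following property. Let $\bar\psi$ be a Couette flow with $|\partial_r\bar\nu|\le\eta$, for instance the geodesic flow on $T^*Q$ with the Sasaki metric, and let $\e>0$ be sufficiently small. Suppose that $\nu_0-\bar\nu$ is smooth, has zero mean, is supported in $W_0$, and satisfies $\|\nu_0-\bar\nu\|_{C^k}\le\e^2$.

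a) The solution of \eqref{euler} with initial vorticity $\nu_0$ exists for all $t\ge0$, and its velocity gradient stays bounded on $W$. There is a shear flow with velocity $u_\infty$ and vorticity $\nu_\infty$, where $\|\nu_\infty-\bar\nu\|_{C^1}\le C\e$, such that
$$
\|u(t)-u_\infty\|_{L^2(M)}\le C\e\,e^{-\gamma t},\qquad
\nu(t)\rightharpoonup\nu_\infty\ \text{ weakly in }L^2(W).
$$

b) If $\nu_0$ is not a shear flow, then
$$
\int_W\nu_\infty^2<\int_W\nu_0^2\qquad\text{and}\qquad
c_0\,e^{\gamma t}\le\|\nabla\nu(t)\|_{L^2}\le Ce^{Ct}\quad\text{for all }t\ge0,
$$
with $c_0>0$ depending on $\nu_0$.
\end{thm}

Since the Casimir $\int_W\nu^2$ is conserved at finite times, we obtain the following.

\begin{cor}
For the initial data above, other than shear flows, no sequence $\nu(t_j)$ with $t_j\to+\infty$ converges in $L^2(W)$. In particular, the shear flows are the only steady, periodic or quasi-periodic solutions in this neighborhood, and the data with non-precompact orbits form an open dense subset of it.
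\end{cor}

\begin{remark}\upshape
The same proof works for $t\to-\infty$, with the stable and unstable directions exchanged. So each non-steady solution connects two shear flows. The value of $k$ is not optimized. The theorem does not cover perturbations that reach the zero section, where hyperbolicity degenerates, and it says nothing about the 2D conjectures themselves.
\end{remark}

Sections 2--5 contain the proof of Theorem \ref{main}. Closed examples are constructed in Section 6.

\section{Mean flow and fluctuations}

\subsection*{A moving frame}

Let $\widehat N\to N$ be the orthonormal frame bundle of $Q$, fibered over $N$ with fiber $O(m-1)$. It is parallelized by the standard fields $X$, $H_i$, $V_i$, $1\le i\le m-1$, and by a basis $R$ of infinitesimal rotations of the fiber. These fields preserve the Haar measure, and
$$
[X,H_i]=-V_i,\qquad [X,V_i]=-H_i,\qquad [H_i,V_i]=X,\qquad [X,R]=0.
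$$
The stable fields $S_i=H_i-V_i$ commute with each other. Together with the unstable fields $U_i=H_i+V_i$ they satisfy, for any function $c(r)$,
\begin{equation}\label{brackets}
[cX,S_i]=cS_i,\qquad [cX,U_i]=-cU_i,\qquad [cX,\partial_r]=-c'X .
\end{equation}

We lift functions from $W$ to $\widehat W=[a,b]\times\widehat N$ without changing notation, and put $n=\dim\widehat W$. Hamiltonian fields are lifted by the formula
\begin{equation}\label{sgrad}
\sgrad\psi=(\partial_r\psi)X-(X\psi)\partial_r+\frac1{2r}\sum_i\big((U_i\psi)S_i-(S_i\psi)U_i\big).
\end{equation}
Since $[H_i,V_i]=X$, the lifts preserve the product of $r^{m-1}dr$ and the Haar measure.

Denote by $T_j$ the {\it non-contracting} fields $U_i,X,\partial_r,R$. The letters $Z,Z'$ stand for any of the $S_i$ and $T_j$. The covectors on $W$ that vanish on all $T_j$ form the bundle
$$
\cE=\{\xi_r=\xi_X=0,\ \xi_H=-\xi_V\}.
$$

\subsection*{The continuity argument}

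Fix intermediate shells $W_0\Subset W_1\Subset W_2\Subset W$ and a cutoff $\chi(r)$, equal to $1$ on $W_2$ and supported in the interior of $W$. We use the standard local theory for \eqref{euler}, which follows from the usual energy estimates, cf.\ \cite{Eb,MB}. Namely, a smooth solution continues as long as $\supp(\nu-\bar\nu)\subset W_1$ and $\|\psi-\bar\psi\|_{C^2(W)}\le1$, and during this time
\begin{equation}\label{crude}
\|\nu(t)\|_{C^3}\le Ce^{Ct}.
\end{equation}

Write $\av{q}(r)$ for the average of $q$ over a level of $r$. Let $F=\av\nu$ on $W$ and $F=\bar\nu$ elsewhere, and put
$$
f=\nu-F,\qquad \phi=\Delta^{-1}f,\qquad v=\sgrad\phi,\qquad G=\psi-\phi,\qquad E(t)=\|\nabla\phi\|_{L^2(M)}.
$$
By \eqref{radial}, $G$ is a function of $r$ on $W$. By \eqref{radial} and the symmetry of $\Delta^{-1}$, the function $\phi$ is orthogonal to every $\rho(r)$ of zero mean, so $\av\phi=0$. Thus $u=cX+v$ on $W$, where $c=\partial_rG$, and \eqref{euler} becomes
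\begin{equation}\label{split}
\partial_tF=-\av{L_vf},\qquad \partial_tf+cXf=F'X\phi-L_vf+\av{L_vf}.
\end{equation}

Put $\e_t=\e e^{-\gamma t}$. We assume that on an interval $[0,t_*]$
\begin{equation}\label{boot}
\supp(\nu-\bar\nu)\subset W_1,\qquad \|\psi-\bar\psi\|_{C^2(W)}\le\delta,\qquad E(t)\le\e_t,
\end{equation}
and we shall improve each of the three conditions. Since $G-\bar\psi=\av{\psi-\bar\psi}$ on $W$, for small $\delta$ we have $a/2\le c\le b+1$ and $|c'|\le2$.

The parameters are chosen in the following order: $\gamma$; then $\eta$ and an aperture $\theta$; then two exponents $\kappa,p$; then $\delta$; and finally $\e$. Constants $C$ do not depend on $\delta$, $\e$, $t_*$ or the solution. The constants $\lambda,C_1,C_2,C_3$ depend only on $Q$ and the shells.

\begin{lem}\label{identities}
a) For any function $h$ one has
\begin{equation}\label{quad}
\Big|\int h\,L_vf\Big|\le C\|h\|_{C^2(W)}E^2 .
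\end{equation}

b) For any section $\sigma$ of $\cE$ supported in $W_2$,
\begin{equation}\label{orr}
\frac d{dt}E^2\le-\frac a2E^2+C_1\|d\phi-\sigma\|_{L^2}^2 .
\end{equation}
\end{lem}

\begin{proof}
Let $\mathbf y$ be a compactly supported divergence-free field. The integral of $L_{\mathbf y}|d\phi|^2$ vanishes, which gives
$$
\int f\,L_{\mathbf y}\phi=\frac12\int(L_{\mathbf y}g^{-1})(d\phi,d\phi).
$$
For $\mathbf y=\sgrad(\chi h)$ the left-hand side equals $\int hL_vf$. This proves a).

Next, $\frac d{dt}E^2=-2\int\phi\,\partial_tf$. The three terms on the right of the equation for $f$ are orthogonal to $\phi$, since $XF'=0$, $L_v\phi=0$ and $\av\phi=0$. Taking $\mathbf y=\chi cX$ we get $\frac d{dt}E^2=-\int B(d\phi,d\phi)$, where by \eqref{metric}
$$
B(\xi,\xi)=(L_{\chi cX}g^{-1})(\xi,\xi)=-2A(\chi c)'\xi_r\xi_X-2\chi c\,(1+r^{-2})(\xi_H,\xi_V).
$$
The norm of $B$ is bounded independently of $A\le1$. On $\cE$ over $W_2$ we have $B(\xi,\xi)=2c|\xi|^2\ge a|\xi|^2$. Now b) follows from Young's inequality.
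\end{proof}

The dynamical input is the exponential mixing of the geodesic flow \cite{Mo,Ra,Li}: there is $\lambda_0>0$ such that for $\tau\ge0$ and functions $q_1,q_2$ on $N$ with $\av{q_2}=0$,
$$
|\av{q_1\cdot q_2\circ\Phi_\tau}|\le \text{const}\cdot e^{-\lambda_0\tau}\|q_1\|_{C^1}\|q_2\|_{C^1}.
$$

\begin{lem}\label{mixing}
There is $\lambda>0$ such that for $\av{q_2}=0$ and $\tau\ge at/2\ge0$,
$$
|\av{q_1\cdot q_2\circ\Phi_\tau}|+|\av{Xq_1\cdot q_2\circ\Phi_\tau}|\le \text{\rm const}\cdot e^{-\lambda t}\|q_1\|_{H^1(N)}\|q_2\|_{H^1(N)},
$$
with a constant depending only on $Q$.
\end{lem}

\begin{proof}
Split $q_1$ and $q_2$ at frequency $\Lambda$ by spectral projections of the Laplacian of $N$. The $C^2$-norms of the low parts are $O(\Lambda^{m+2}\|q_i\|_{L^2})$, and we apply the mixing estimate to them. The $L^2$-norms of the high parts are at most $\Lambda^{-1}\|q_i\|_{H^1}$. In a term containing a high part, move $X$ to the other factor if necessary and use the Cauchy--Schwarz inequality. Finally, let $\Lambda$ be a small power of $e^{\tau}$.
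\end{proof}

We fix $\gamma=\min(\lambda/4,\,a/8)$.

\section{Regularity in the non-contracting directions}

The derivatives of $\nu$ along the $S_i$ grow exponentially. We now show that its derivatives along a complementary moving distribution grow at an arbitrarily small rate.

Put $\tilde\psi=\chi(\psi-\bar\psi)$, $\tilde u=\sgrad\tilde\psi$ and
$$
D=\partial_t+rX+\tilde u .
$$
Then $D\nu=0$, and the flow of $D$ preserves $\widehat W$ and its volume. Regard $S=(S_i)$ and $T=(T_j)$ as columns, and write
$$
[D,S]=K_{SS}S+K_{ST}T,\qquad [D,T]=K_{TS}S+K_{TT}T .
$$
Define a matrix function $w$ on $\widehat W$ by the Riccati equation
\begin{equation}\label{riccati}
Dw=Pw-K_{TS}-wK_{SS},\qquad P=K_{TT}+wK_{ST},\qquad w|_{t=0}=0 .
\end{equation}
Then the fields $Y=T+wS$ satisfy
\begin{equation}\label{DY}
[D,Y]=PY .
\end{equation}
The perturbation $\tilde u$ enters \eqref{riccati} only through the components of $[\tilde u,T]+w[\tilde u,S]$. Up to terms linear in $\tilde u$, these are minus the $Y$-derivatives of the components of $\tilde u$. So {\it no other derivatives of $\tilde u$ occur in \eqref{riccati}}.

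Let $Y^I$ denote a composition of $|I|$ of the fields $Y_j$. Introduce the arrays
$$
\Omega_l=(Y^I\nu)_{|I|=l},\qquad \Theta_l=(Y^IZZ'\tilde\psi)_{|I|=l},\qquad \Xi_l=(Y^IZw)_{|I|=l-1},
$$
where $\Xi_0$ is empty. Let $\cP_l$ be the algebra of polynomials in $w$, $Z\tilde\psi$ and the entries of these arrays of index at most $l$. Its coefficients are functions all of whose spatial derivatives are bounded uniformly in time. Clearly $Y_j\cP_l\subset\cP_{l+1}$.

\begin{prop}\label{striated}
Let $\kappa>0$ and $1<p<\infty$. If $\delta$ is small enough, then $w$ is defined on $[0,t_*]$, $|w|\le C\delta$, and for $l\le k$
$$
\|\Omega_l\|_{L^p}+\|\Theta_l\|_{L^p}+\|\Xi_l\|_{L^p}\le Ce^{\kappa\gamma t}\le C\e_t^{-\kappa}.
$$
\end{prop}

\begin{proof}
In this proof replace the field $\partial_r$ by $\vartheta\partial_r$, where $\delta\ll\vartheta\ll\kappa\gamma$. This only multiplies one of the $Y_j$ by a constant. By \eqref{brackets}, the matrix $K$ is now within $O(\vartheta)$ of the diagonal matrix with entries $r$ on the $S_i$, $-r$ on the $U_i$, and $0$ elsewhere. As long as $|w|\le1$, equation \eqref{riccati} gives $D|w|\le-\frac a2|w|+C\delta$. Hence $|w|\le C\delta$, and the elements of $\cP_0$ are bounded.

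Let $z=(Z'\tilde\psi)$. We claim that for $l=|I|\ge1$ the following congruences hold modulo $\cP_{l-1}$:
\begin{align}
ZY^Iz&\equiv Y^IZz+\Xi_l*Sz,\label{c1}\\
D\Omega_l&\equiv\mathcal A_l\,\Omega_l,\label{c2}\\
D\Xi_l&\equiv\mathcal B_l\,\Xi_l+\mathcal C_l\,\Theta_l.\label{c3}
\end{align}
Here $*$ is a bilinear expression with constant coefficients. The matrices $\mathcal A_l,\mathcal B_l,\mathcal C_l$ have entries in $\cP_0$, and the symmetric parts of $\mathcal A_l$ and $\mathcal B_l$ are bounded above by $O(\vartheta)$, with constants depending only on $m$.

For $l=1$, congruence \eqref{c1} holds because $[Z,Y]-(Zw)S$ has coefficients in $\cP_0$. Congruence \eqref{c2} is \eqref{DY} applied to $\nu$. For \eqref{c3} write
$$
DZw=[D,Z]w+Z(Dw).
$$
The first term contributes the matrix $K$ to $\mathcal B_1$. Its symmetric part is at most $r+O(\vartheta)$. The part of $Dw$ due to $rX$ is linear in $w$ and contributes a matrix with symmetric part at most $-r+O(\vartheta)$. Thus the two leading contributions cancel. The part of $Dw$ due to $\tilde u$ is linear in $(z,Yz)$, with coefficients polynomial in $w$. By \eqref{c1} its $Z$-derivative is congruent to $O(\delta)\Xi_1+\mathcal C_1\Theta_1$.

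To pass from $l$ to $l+1$, apply $Y_j$. The terms in which $Y_j$ falls on $Sz$, on one of the matrices, or on the remainder belong to $\cP_l$. So does $[Z,Y_j]Y^Iz$, by \eqref{c1}. Commuting $Y_j$ with $D$ adds one copy of $P$ to $\mathcal A_l$ and $\mathcal B_l$, and the symmetric part of $P$ is at most $O(\vartheta)$. The claim follows.

The vector $z$ satisfies a first order system $\cL z=(0,\Delta\tilde\psi)$ with smooth coefficients and injective symbol. It consists of the equations $d(d\tilde\psi)=0$ and $(\Delta+\sum R^2)\tilde\psi=\Delta\tilde\psi$. Moreover,
$$
\Delta\tilde\psi=\nu-\bar\nu+[\Delta,\chi](\psi-\bar\psi).
$$
The last term has bounded derivatives of all orders, since $\psi-\bar\psi$ is harmonic near $\supp d\chi$. By \eqref{c1}, $\cL Y^Iz$ is congruent to $(0,Y^I\nu)+O(\delta)\Xi_l$. Apply the Calder\'on--Zygmund estimate to the compactly supported vector $Y^Iz$, whose entries lie in $\cP_{l-1}$, and use \eqref{c1} again. This gives
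$$
\|\Theta_l\|_{L^p}\le C\big(\|\Omega_l\|_{L^p}+\delta\|\Xi_l\|_{L^p}+\mathcal R_l\big),
$$
where $\mathcal R_l$ is the sum of the $L^p$-norms of finitely many elements of $\cP_{l-1}$. We include in it the remainders of \eqref{c2} and \eqref{c3}. The flow of $D$ preserves volume, so for $C\delta\le\vartheta$ we obtain
\begin{align*}
\tfrac d{dt}\|\Omega_l\|_{L^p}&\le O(\vartheta)\|\Omega_l\|_{L^p}+C\mathcal R_l,\\
\tfrac d{dt}\|\Xi_l\|_{L^p}&\le O(\vartheta)\|\Xi_l\|_{L^p}+C\|\Omega_l\|_{L^p}+C\mathcal R_l .
\end{align*}

The degrees of all the remainders are at most some $d=d(m)$. Use these inequalities at level $l$ with the exponent $p\,d^{\,k-l}$. H\"older's and Gronwall's inequalities give, by induction on $l$, bounds of the form $Ce^{O(\vartheta)t}$. The constant in the exponent depends only on $m$, so it remains to take $\vartheta$ small.
\end{proof}

Call a quantity {\it slow} if it is $O(\e_t^{-\kappa})$, by default in $L^p$. Only finitely many polynomials from $\cP_k$ occur below. Since $\kappa$ and $p$ are arbitrary, we may assume that all of them are slow.

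\begin{cor}\label{mean}
The norms $\|F\|_{C^{k-1}}$ and $\|G\|_{C^{k+1}(W)}$ are slow, and
$$
\|\partial_tF\|_{C^1}\le C\e_t,\qquad \|F-\bar\nu\|_{C^1}+\|G-\bar\psi\|_{C^2(W)}\le C\e .
$$
In particular, $|F'|\le2\eta$ for small $\e$.
\end{cor}

\begin{proof}
Let $Y_r=\partial_r+\sum w_{ri}S_i$ be the field corresponding to $\partial_r$. Integration by parts on a level gives
$$
\partial_r\av q=\av{Y_rq+\textstyle\sum(S_iw_{ri})q}.
$$
Thus for $q\in\cP_0$ the derivative $\partial_r^l\av q$ is the average of an element of $\cP_l$, and $\av q$ is slow in $C^{k-1}$. This applies to $F$, and the bound for $G$ follows from \eqref{radial}. It also shows that
$$
\partial_tF=r^{1-m}\partial_r\big(r^{m-1}\av{\nu X\tilde\psi}\big)
$$
is slow in $C^{k-2}$. On the other hand, by \eqref{split} and \eqref{quad}, the Fourier transform of $\partial_tF$ at frequency $\xi\in\R$ is $O((1+\xi^2)\e_t^2)$. Therefore
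$$
\|\partial_tF\|_{C^1}\le C(\Lambda^4\e_t^2+\Lambda^{4-k}\e_t^{-\kappa})\qquad\text{for all }\Lambda\ge1.
$$
Take $\Lambda=\e_t^{-1/4}$, integrate in time, and use \eqref{radial}.
\end{proof}

From now on we also allow these slow derivatives of $F$ and $G$ as coefficients in $\cP_l$.

We next express Proposition \ref{striated} in terms of frequencies. Fix a small $\theta>0$. Cover $W_1$ by finitely many Darboux charts lying in $W_2$, with coordinates $x$ that are orthonormal at the centers $x_\alpha$. Choose smooth functions with $\chi_0^2+\sum_\alpha\chi_\alpha^2=1$ on $M$, where $\chi_\alpha$ is supported in its chart and $\chi_0$ vanishes near $W_1$. Put
$$
\Gamma_\alpha=\{\xi\in T^*_{x_\alpha}M=\R^{2m}:\ {\rm dist}(\xi,\cE)\le\theta|\xi|\}.
$$
Recall that $\cE$ is the annihilator of the $T_j$. If the charts, and then $\delta$, are small enough, then on the preimage of each chart in $\widehat W$
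\begin{equation}\label{cones}
|\xi|\le C|S(\xi\cdot x)|\ \text{ for }\xi\in\Gamma_\alpha,\qquad
|\xi|\le C|Y(\xi\cdot x)|\ \text{ for }\xi\notin\Gamma_\alpha .
\end{equation}

\begin{cor}\label{fourier}
For $\xi\notin\Gamma_\alpha$ and $|\xi|\ge1$ the Fourier transforms in the chart satisfy
$$
|\widehat{\chi_\alpha\phi}(\xi)|+|\widehat{\chi_\alpha L_vf}(\xi)|\le C|\xi|^{2-k}\e_t^{-\kappa}.
$$
\end{cor}

\begin{proof}
Write $L_vf=\dv(fv)$ and integrate by parts once, which costs a factor $|\xi|$. Lift the integrals to $\widehat W$. The operator
$$
i\,|Y(\xi\cdot x)|^{-2}\sum_jY_j(\xi\cdot x)\,Y_j
$$
fixes $e^{-i\xi\cdot x}$, and its coefficients are homogeneous of degree $-1$ in $\xi$. Integrate by parts with it $k-1$ times. The denominators are controlled by \eqref{cones}. The numerators are slow, since $\dv Y_j\in\cP_1$ and the functions $f$, $Z\phi$ agree with elements of $\cP_0$ over $W_2$.
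\end{proof}

\section{Decay of the kinetic energy}

We first show that smooth observables see only a small fraction of the fluctuation $f$.

\begin{lem}\label{weak}
Put $k_1=10m+15$. For every smooth $h$ with $\nabla h\in L^2(M)$,
$$
\Big|\int f(t)\,h\Big|\le C_2\,\eta\,\e_t\|\nabla h\|_{L^2}+C\e_t^{3/2}\|h\|_{C^{k_1}(W)} .
$$
\end{lem}

\begin{proof}
We work on $W$ and subtract $\av h$ from $h$. This changes neither the integral nor the derivatives of $h$ along the levels. For $0\le s\le t$ put
$$
h_s(r,\cdot)=h(r,\cdot)\circ\Phi_\tau,\qquad \tau=\int_s^tc(s',r)\,ds'\ge\frac a2(t-s).
$$
Then $\partial_sh_s+cXh_s=0$ and $\av{h_s}=0$. Hence \eqref{split} gives
$$
\int f(t)h=\int f(0)h_0+\int_0^t\!\!\int F'(X\phi)\,h_s\,ds-\int_0^t\!\!\int(L_vf)\,h_s\,ds .
$$

Apply Lemma \ref{mixing} on each level. The first term is at most $C\e^2e^{-\lambda t}\|h\|_{C^1}$, which is bounded by $C\e_t^2\|h\|_{C^1}$. For the second term, use the Poincar\'e inequality on $N$. Since $A\le1$, the metric \eqref{metric} controls the derivatives along $N$ independently of $A$. So the second term is at most
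$$
\text{const}\cdot\eta\int_0^te^{-\lambda(t-s)}\e_s\,ds\ \|\nabla h\|_{L^2}\le C_2\eta\,\e_t\|\nabla h\|_{L^2}.
$$

In the third term normalize $\|h\|_{C^{k_1}(W)}=1$. Write the inner integral as $\sum_\alpha\int(\chi_\alpha L_vf)(\chi_\alpha h_s)$ and use Plancherel's formula. By \eqref{quad} and Lemma \ref{mixing}, for all $\xi$
$$
|\widehat{\chi_\alpha L_vf}(\xi)|\le C(1+|\xi|)^2\e_s^2,\qquad
|\widehat{\chi_\alpha h_s}(\xi)|\le C(1+|\xi|)e^{-\lambda(t-s)}.
$$
At each high frequency one of the two factors is much smaller. Outside $\Gamma_\alpha$ it is the first one, by Corollary \ref{fourier}. Inside $\Gamma_\alpha$ it is the second one. Indeed, \eqref{brackets} gives $S^Ih_s=e^{-|I|\tau}(S^Ih)\circ\Phi_\tau$, where $\Phi_\tau$ also denotes the flow of $X$ on $\widehat N$. Integrating by parts along the $S_i$ and using \eqref{cones}, we get $|\widehat{\chi_\alpha h_s}(\xi)|\le C|\xi|^{-k_1}$.

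In both cases the product is $O(|\xi|^{2-k_1}\e_t^{-\kappa})$. Splitting the integral at $|\xi|=\Lambda\ge1$, we bound the third term by
$$
C\big(\Lambda^{2m+3}\e_t^2+t\,\e_t^{-\kappa}\Lambda^{2m+2-k_1}\big).
$$
Choose $\Lambda^{2m+3}=\e_t^{-1/2}$. Then $\Lambda^{2m+2-k_1}\le\e_t^2$, and for $\kappa\le1/4$ the whole expression is $O(\e_t^{3/2})$.
\end{proof}

The rest of the energy is carried by frequencies close to $\cE$, where it is absorbed by the mean flow.

\begin{prop}\label{energy}
Let $\eta$ and $\theta$ be small enough in terms of $Q$ and the shells. Then $E(t)\le\e_t/2$ on $[0,t_*]$ for all sufficiently small $\e$.
\end{prop}

\begin{proof}
On each chart choose an orthonormal coframe whose first $m-1$ elements span $\cE$. We may assume the charts so small that the dual frame differs from a constant one by at most $\theta$. Define $\Lambda$ by $\Lambda^{k_1+m}=\e_t^{-1/4}$. Let $\Pi$ be the Fourier projection to $\{|\xi|\le\Lambda\}$, acting on the components of a 1-form in this coframe. Write $d\phi=\zeta+\zeta'$, where
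$$
\zeta=\chi_0^2\,d\phi+\sum_\alpha\chi_\alpha\Pi(\chi_\alpha d\phi),\qquad
\zeta'=\sum_\alpha\chi_\alpha(1-\Pi)(\chi_\alpha d\phi).
$$
Unmarked norms below are $L^2$-norms.

The charts preserve volume, so the operator taking $d\phi$ to $\zeta$ is self-adjoint and lies between $0$ and $1$. Let $dh$ be the orthogonal projection of $\zeta$ to the square-integrable differentials, with $h$ of zero mean on $W$. Then
$$
\|\zeta\|^2\le\int(\zeta,d\phi)=-\int fh,\qquad \|\nabla h\|\le\|\zeta\|\le\e_t .
$$
Since $\phi$ is harmonic near $\supp\chi_0$, Bernstein's inequality bounds the $C^{k_1}$-norm of $\zeta$ near $W$ by $C\Lambda^{k_1+m}\e_t$. Interior estimates for $\Delta h=\dv\zeta$ give the same bound for $\|h\|_{C^{k_1}(W)}$. By Lemma \ref{weak},
\begin{equation}\label{low}
\|\zeta\|^2\le C_2\eta\,\e_t^2+C\e_t^{9/4}.
\end{equation}

Let $\sigma$ be the pointwise projection of $\zeta'$ to $\cE$. The components of the $\alpha$-th term of $\zeta'-\sigma$ are $\chi_\alpha(1-\Pi)(\chi_\alpha\,\mathbf e\phi)$, where $\mathbf e$ is a frame vector annihilated by $\cE$. For the constant field $\mathbf e_\alpha=\mathbf e(x_\alpha)$ we have
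$$
\chi_\alpha\,\mathbf e\phi=\mathbf e_\alpha(\chi_\alpha\phi)-\phi\,\mathbf e_\alpha\chi_\alpha+O(\theta|\chi_\alpha d\phi|).
$$
Here $\|(1-\Pi)(\phi\,\partial\chi_\alpha)\|\le C\Lambda^{-1}E$. On $\Gamma_\alpha$ we have $|\xi(\mathbf e_\alpha)|\le\theta|\xi|$, and outside $\Gamma_\alpha$ we use Corollary \ref{fourier}. Therefore
$$
\|(1-\Pi)(\chi_\alpha\,\mathbf e\phi)\|\le O(\theta)\|\chi_\alpha d\phi\|+C\Lambda^{-1}\e_t+C\Lambda^{m+3-k}\e_t^{-\kappa},
$$
where the constant in $O(\theta)$ depends only on $m$. Since $k-m-3\ge6(k_1+m)$, the last term is $O(\e_t^{5/4})$.

Sum over $\alpha$, using $\|\sum\chi_\alpha q_\alpha\|^2\le\sum\|q_\alpha\|^2$, and add \eqref{low}. We get
$$
\|d\phi-\sigma\|^2\le\big(2C_2\eta+O(\theta^2)+o(1)\big)\e_t^2,
$$
where $o(1)\to0$ as $\e\to0$, uniformly in $t$. For small $\eta$, $\theta$ and $\e$, inequality \eqref{orr} becomes $\frac d{dt}E^2\le-\frac a2E^2+\frac a{32}\e_t^2$. Since $2\gamma\le a/4$ and $E(0)\le C\e^2$, we conclude that
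$$
E(t)^2\le E(0)^2e^{-at/2}+\e_t^2/8\le\e_t^2/4 .\qedhere
$$
\end{proof}

\section{The velocity gradient and the limit flow}

It remains to improve the first two conditions in \eqref{boot}. The usual logarithmic estimate would allow the Hessian of $\phi$ to grow linearly in time. We show instead that its stable block is transported by the flow up to an integrable error, and that all its other entries decay.

\begin{prop}\label{lipschitz}
There is $\beta=\beta(m)>0$ such that, for a suitable choice of $\kappa$, $p$ and $\delta$,
$$
\|\phi\|_{C^1(W)}\le C\e_t^{\beta},\qquad \|\phi\|_{C^2(W)}\le C\e^{\beta}\qquad\text{on }[0,t_*].
$$
\end{prop}

\begin{proof}
Call a quantity {\it small} in a given norm if it is $O(\e_t^\beta)$ for some $\beta>0$ depending only on $m$. Call it {\it weakly small} if it is small in the dual of $C^j$ for some $j=j(m)$. Suppose that a function supported in $\supp\chi$ is weakly small, and is slow in $W^{1,2n}\subset C^{1/2}$. Mollification shows that it is then small in $L^\infty$, provided that $\kappa$ is small in terms of $m$. We use this interpolation finitely many times, which fixes $\kappa$.

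Put $\tilde\phi=\chi\phi$ and $\tilde f=\Delta\tilde\phi=f+[\Delta,\chi]\phi$, and now let $z=(Z\tilde\phi)$. Then
$$
D=\partial_t+\tilde cX+\sgrad\tilde\phi,\qquad \tilde c=\partial_r\big(\bar\psi+\chi(G-\bar\psi)\big)\ge a/2 .
$$

{\it Step 1: the functions $z$, $Dz$, $Yz$, $YDz$ are small in $L^\infty$.}
By \eqref{boot}, $z$ is small in $L^2$. By \eqref{split} and \eqref{quad}, $\partial_tf$ is weakly small, and by duality so is $\partial_t\phi$ on $W$. The functions $\phi$ and $\partial_t\phi$ are harmonic near $\supp d\chi$, so they are small there with all their derivatives. Together with Corollary \ref{mean} this shows that
\begin{equation}\label{Df}
D\tilde f=-\partial_tF+F'X\phi+D([\Delta,\chi]\phi)
\end{equation}
and $YD\tilde f$ are slow.

Commute the system $\cL z=(0,\tilde f)$ with $D$. The entries of $[\cL,D]z$ lie in $\cP_0$, so $Dz$ is slow in $W^{1,p}$. Commuting once more, with $Y$, produces elements of $\cP_1$ and products of $\nabla Y$ with $\nabla Dz$. Hence $YDz$ is slow in $W^{1,p}$. The same holds for $z$ and $Yz$, by Proposition \ref{striated} and \eqref{c1}.

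The function $Dz=\partial_tz+\dv(z(rX+\tilde u))$ is weakly small. So $z$ and $Dz$ are small in $L^\infty$. If $q$ is small in $L^\infty$, then $Yq=\dv(qY)-q\dv Y$ is weakly small. A second interpolation treats $Yz$ and $YDz$. By \eqref{Df}, $D\tilde f$ is also small in $L^\infty$.

{\it Step 2: the non-contracting derivatives are small.}
By \eqref{brackets}, the part of \eqref{riccati} due to $\tilde cX$ is a triangular linear system for $w$. Its diagonal entries are at most $-a/2$ and its other entries are bounded. The remaining part is $O(|z|+|Yz|)$. Hence $w$ is small in $L^\infty$. Since $T=Y-wS$, it follows that $Tz$ is small in $L^\infty$ and $TDz$ is small in $L^p$.

By \eqref{sgrad}, the stable components of $\sgrad\tilde\phi$ are $U_i\tilde\phi/2r$. All their first derivatives are $O(|z|+|Tz|)$, because $ZU_i=U_iZ+[Z,U_i]$. Consequently
\begin{equation}\label{triangular}
K_{TS}\ \text{ and }\ K_{SS}-\tilde c\cdot{\rm Id}\ \text{ are small in }L^\infty,
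\end{equation}
while $K_{ST}$ and $K_{TT}$ are bounded. In particular, $DTz=TDz+[D,T]z$ is small in $L^p$.

{\it Step 3: the stable block is almost transported.}
Put
$$
q_{ii'}=S_iS_{i'}\tilde\phi,\qquad y_i=(D+\tilde c)S_i\tilde\phi .
$$
By the previous steps, $y$ and $Ty$ are small in $L^p$. By \eqref{triangular}, the difference
\begin{equation}\label{Sy}
S_iy_{i'}-Dq_{ii'}=(\tilde cS_i-[D,S_i])S_{i'}\tilde\phi
\end{equation}
is small in $L^\infty$. The matrix $q$ is symmetric, so $S_iy_{i'}-S_{i'}y_i$ is small. Next, by \eqref{metric},
$$
\tfrac14(1+r^{-2})\sum_iq_{ii}-\tilde f
$$
is a combination of $z$ and $Tz$ with smooth time-independent coefficients. Apply $D$ to this identity. Since $Dr=-X\tilde\phi$ and $D\tilde f$ are small, $\sum Dq_{ii}$ is small in $L^p$. By \eqref{Sy}, so is $\sum S_iy_i$.

The operator
$$
y\mapsto\Big(T_jy_i,\ \ S_iy_{i'}-S_{i'}y_i,\ \ \sum_iS_iy_i\Big)
$$
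has an injective symbol, and $y$ has compact support in the interior of $\widehat W$. By the Calder\'on--Zygmund estimate, $\nabla y$ is small in $L^p$. Using \eqref{Sy} again we get
$$
\|Dq\|_{L^p}\le C\e_t^{\beta_1},
$$
with $\beta_1=\beta_1(m)$ independent of $p$.

{\it Step 4: integration along trajectories.}
By \eqref{crude}, $\|Dq\|_{C^1}\le Ce^{C_*t}$, with $C_*$ independent of $p$. Therefore
$$
\|Dq\|_{L^\infty}\le C\|Dq\|_{L^p}^{p/(p+n)}\|Dq\|_{C^1}^{n/(p+n)}\le C\e_t^{\beta_1/2}
$$
if $p$ is large enough. This fixes $p$. Integrating along the flow of $D$, we obtain $\|q\|_{L^\infty}\le C(\e^2+\e^{\beta_1/2})$. The other second derivatives of $\tilde\phi$ are $O(|z|+|Tz|)$. Finally, $\phi=\tilde\phi$ on $W_2$, while on $W\setminus W_2$ the harmonic function $\phi$ is $O(E)$ in $C^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
a) By Corollary \ref{mean} and Proposition \ref{lipschitz}, $\|\psi-\bar\psi\|_{C^2(W)}\le\delta/2$ for small $\e$. Since $Dr=-X\tilde\phi$, the coordinate $r$ changes by at most $C\e^\beta$ along each trajectory. Hence $\supp(\nu-\bar\nu)$ stays in a $C\e^\beta$-neighborhood of $W_0$. Together with Proposition \ref{energy}, this improves all three conditions in \eqref{boot}. So the solution is global and satisfies \eqref{boot} for all $t\ge0$.

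By Corollary \ref{mean}, $F(t)$ converges to a shear flow $\nu_\infty$, with $\|F(t)-\nu_\infty\|_{C^1}\le C\e_t$. Then \eqref{radial} gives $\|u-u_\infty\|_{L^2}\le E+C\e_t\le C\e_t$. The functions $f(t)$ are uniformly bounded and tend to zero as distributions, so $\nu(t)\rightharpoonup\nu_\infty$.

b) Equation \eqref{split} gives $\frac12\frac d{dt}\|f\|_{L^2}^2=\int fF'X\phi$, and $|X\phi|\le|\nabla\phi|$ because $A\le1$. From $E^2=-\int f\phi$ and the Poincar\'e inequality on the levels we get $E\le C_3\|f\|_{L^2}$. Hence
$$
\Big|\frac d{dt}\|f\|_{L^2}\Big|\le2\eta E\le2\eta\min\big(\e_t,\ C_3\|f\|_{L^2}\big).
$$
By the first bound, $\|f(t)\|_{L^2}=\ell+O(e^{-\gamma t})$ for some $\ell\ge0$. By the second, $\|f(t)\|_{L^2}\ge e^{-2\eta C_3t}\|f(0)\|_{L^2}$. We require in addition that $2\eta C_3<\gamma$. Then $f(0)\ne0$ forces $\ell>0$.

Since $\int_W\nu^2=\int_WF^2+\int f^2$ is conserved, we have $\int_W\nu_\infty^2=\int_W\nu_0^2-\ell^2$. Furthermore,
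$$
\|f\|_{L^2}^2=\int f\nu=-\int(\nabla\phi,\nabla\nu)\le\e_t\|\nabla\nu\|_{L^2},
$$
and the left-hand side is bounded away from zero. This gives the lower bound for the gradient. The upper bound is \eqref{crude}.
\end{proof}

\section{Couette flows on closed symplectic manifolds}

On a closed manifold the vorticity has zero mean, so it cannot be a nonzero constant. This is the reason for allowing the coefficient $A$ and a variable $\bar\nu$ in Theorem \ref{main}.

\begin{thm}\label{closed}
Let $(M^{2m},\omega)$, $m\ge2$, be a closed connected symplectic manifold containing a Lagrangian submanifold diffeomorphic to a closed hyperbolic manifold $Q$. Then $M$ has a compatible metric with a Couette flow $\bar\psi$ satisfying the hypothesis of Theorem \ref{main}. The conclusions of that theorem hold, in particular, for all isovortical initial data $\nu_0=\bar\nu\circ\Psi$, where $\Psi$ is any symplectomorphism sufficiently $C^k$-close to the identity.
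\end{thm}

\begin{proof}
Choose the shells so that $\{r\le3b\}$ lies in a Weinstein neighborhood of $Q$. This determines $\eta$. Take a smooth function $\rho\not\equiv0$ on $M$ of zero mean, which is a nonincreasing function of $r$ on $W$ and has $\supp d\rho$ in the interior of $W_0$. We construct a vector field of divergence $\rho$ and then make a multiple of it a gradient.

On $\{r\le3b\}$ take
$$
\mathbf y_-=y(r)\partial_r,\qquad y(r)=r^{1-m}\int_0^r\rho(s)\,s^{m-1}ds .
$$
The integral first increases and then decreases to a positive value, because $\rho<0$ outside $\{r\le3b\}$ and $\int\rho=0$. So $y>0$ for $r>0$.

On $M_+=M\setminus\{r<2b\}$ take any compatible metric $g_+$. Solve $\Delta\psi_+=\rho$ with $\psi_+=0$ on the boundary, and put $\mathbf y_+=\nabla\psi_+$. By Hopf's lemma, $\mathbf y_+r>0$ on a thin collar of $\partial M_+$.

The fields $\mathbf y_\pm$ have the same divergence on the collar and the same flux through $\partial M_+$. Since $N$ is connected, $i_{\mathbf y_+-\mathbf y_-}\mu=d\varpi$ on the collar for some form $\varpi$. Let $\chi_1(r)$ increase from $0$ to $1$ inside the first half of the collar, and join $\mathbf y_-$ to $\mathbf y_+$ by
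$$
i_{\mathbf y}\mu=i_{\mathbf y_-}\mu+d(\chi_1\varpi).
$$
The resulting field on $M$ has $\dv\mathbf y=\rho$. On the collar it satisfies
$$
\mathbf yr=(1-\chi_1)\,\mathbf y_-r+\chi_1\,\mathbf y_+r>0.
$$

Let $\tau>0$ be small. Choose a positive $A(r)$, equal to $1$ near $r=0$ and to $\tau y/r$ for $a\le r\le3b/2$. Set $\bar\psi=r^2/2$ from $r=a$ to the middle of the collar, and continue it to $r\le a$ by $\bar\psi'=\tau y/A$. It is smooth at the zero section, where $y$ is linear in $r$. Let $\chi_2(r)$ increase from $0$ to $1$ inside the second half of the collar. On the rest of $M$ put
$$
\bar\psi=(1-\chi_2)\,r^2/2+\chi_2\,(\tau\psi_++C),
$$
with $C$ so large that $\tau\psi_++C>r^2/2$ on the collar. Then $\mathbf y\bar\psi>0$ from $r=a$ to the end of the collar.

We take the metric $g_A$ on $\{r\le3b/2\}$, and $g_+$ near the end of the collar and beyond it. In both regions $\nabla\bar\psi=\tau\mathbf y$, that is, the almost complex structure satisfies $J(\tau\mathbf y)=\sgrad\bar\psi$. In between,
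$$
\omega(\tau\mathbf y,\sgrad\bar\psi)=\tau\,\mathbf y\bar\psi>0,
$$
so the same formula defines a compatible $J$ on the symplectic plane field spanned by these two vectors. Compatible complex structures on its skew-orthogonal complement form a bundle with contractible fibers. Hence $J$ extends to all of $M$.

For the resulting metric $\nabla\bar\psi=\tau\mathbf y$ and $\bar\nu=\tau\rho$ everywhere. For small $\tau$ we have $A\le1$ and $|\partial_r\bar\nu|\le\eta$ on $W$. Finally, if $\Psi$ is $C^k$-close to the identity, then $\bar\nu\circ\Psi-\bar\nu$ is $C^k$-small, has zero mean, and is supported in $W_0$.
\end{proof}

\begin{cor}
(a) Every closed connected symplectic four-manifold has a compatible metric with a nonzero steady flow such that all sufficiently close isovortical solutions converge exponentially to steady flows.

(b) Closed symplectic manifolds with this property exist in every dimension $2m\ge4$.
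\end{cor}

Indeed, Givental \cite{Gi} constructed Lagrangian embeddings into $\R^4$, and hence into any Darboux ball, of the closed non-orientable surfaces of Euler characteristic $-4j$, $j\ge1$. These surfaces are hyperbolic. For (b), the Nash--Tognoli theorem \cite{To} and resolution of singularities realize any closed hyperbolic $m$-manifold as the real locus of a smooth complex projective variety. The real locus is Lagrangian for the Fubini--Study form.

\begin{remark}\upshape
Exponential mixing holds for every closed manifold of negative curvature \cite{Li}. Our proof uses in addition that all stable directions contract at the same rate. This gives the cancellations in \eqref{c3} and \eqref{Sy}. When the rates differ, we do not know whether the velocity gradient stays bounded.
\end{remark}

\begin{conjecture}
The exponential convergence of the velocity in Theorem \ref{main} holds for the geodesic flow of any closed manifold of negative sectional curvature.
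\end{conjecture}

\end{document}
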